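\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\kf}[2]{\|#1\|_{(2,#2)}}

\begin{document}

\title[Random Hankel matrices with a variance profile]{Singular values of random Hankel matrices with an arbitrary variance profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hankel matrices whose anti-diagonals are independent, symmetric and sub-Gaussian, with arbitrary variances. We determine all their expected Ky-Fan norms up to constant factors, and all their expected singular values up to constant factors in the value and in the index. The constants do not depend on the size, the rank or the variances. The Ky-Fan norms of symmetric Toeplitz matrices obey the same formula. For the largest singular value, we obtain a necessary and sufficient condition for a Gaussian or Rademacher Taylor series to have bounded mean oscillation.
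\end{abstract}

\maketitle

\section{Introduction}
Our object is the random Hankel matrix
\begin{equation}\label{model}
H=(a_{i+j}\,\xi_{i+j})_{i,j\geq 0},
\end{equation}
where $(a_n)_{n\geq0}$ is a deterministic sequence of non-negative numbers and the $\xi_n$ are independent symmetric real random variables such that
$$\E[\xi_n^2]=1\quad\text{and}\quad \p(|\xi_n|>t)\leq 2e^{-t^2/\kappa^2}\quad\text{for all } t>0.$$
Standard Gaussian variables and random signs are the main examples. We write $s_1(H)\geq s_2(H)\geq\ldots$ for the singular values of $H$ and
$$\kf{H}{r}=\Big(\sum_{k=1}^r s_k(H)^2\Big)^{1/2}$$
for its Ky-Fan $(2,r)$-norm. The question is to read off the size of these quantities from the variances $a_n^2$.

For Gaussian matrices with independent entries and arbitrary variances, the Schatten norms and the operator norm were determined by Lata{\l}a, van Handel and Youssef~\cite{LHY}. Less is known for Hankel and Toeplitz matrices. For $n\times n$ Toeplitz matrices with equal variances, the operator norm is of order $\sqrt{n\log n}$, see Meckes~\cite{Meckes} and Adamczak~\cite{Adamczak}, and Sen and Vir\'ag~\cite{SV} found the exact constant. For general variances, the non-commutative Khintchine inequality leaves a gap of $\sqrt{\log n}$. Peller's theorem~\cite{Peller} describes the Schatten $p$-norms of Hankel matrices for each fixed $p<\infty$, but it does not determine the operator norm or the individual singular values.

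The case $r=1$ is an old question in function theory. By the theorems of Nehari and Fefferman, $H$ is bounded on $\ell^2$ exactly when $F(z)=\sum_n a_n\xi_nz^n$ belongs to BMOA, the space of analytic functions of bounded mean oscillation. Set $\sigma_k^2=\sum_{2^k\leq n<2^{k+1}}a_n^2$. Sledd~\cite{Sledd} proved in 1981 that $\sum_k k\sigma_k^2<\infty$ is sufficient. For Gaussian coefficients, Nishry and Paquette~\cite{NP} weakened this to $\sum_k\sup_{l\geq k}\sigma_l^2<\infty$, and deduced an upper bound on the norm of Gaussian Hankel matrices. Their condition is optimal under a regularity assumption. Necessary and sufficient conditions are known for bounded functions~\cite{MP} and for Bloch functions~\cite{Gao}, but we know of none for BMOA.

We answer the question for every sequence $(a_n)$ and every rank. Cut the sequence $(a_n^2)$ into consecutive blocks of length $N$, discard the first block, and let
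$$\C_N=\mathrm{conv}\big\{(a^2_{jN+m})_{0\leq m<N}\ :\ j\geq 1\big\}\subset\mathbb R_+^N$$
be the set of finite convex combinations of the others. To each $v\in\mathbb R_+^N$ we attach in Section~2 an explicit truncated entropy sum $J_L(v)$. We then define
\begin{equation}\label{Phi}
\Phi(r)=\Big(\sum_{n\geq r}a_n^2\Big)^{1/2}+\sup_{N\geq r}\ \sup_{v\in\C_N}J_{N/r}(v),
\end{equation}
where $N$ runs over the powers of two. Our main results are the bounds
$$\E\kf{H}{r}\asymp\Big(\sum_{n<r}(n+1)a_n^2\Big)^{1/2}+\sqrt r\,\Phi(r),$$
$$c\,\Phi(C_0r)\leq \E[s_r(H)]\quad\text{and}\quad \E[s_{2r}(H)]\leq C\,\Phi(r),$$
with constants depending on $\kappa$ only.

Section~2 defines $J_L(v)$ and lists the classical tools that we use. Section~3 treats circulant matrices, to which Hankel matrices are compared in Section~4. Section~5 gives the consequences for random Taylor series and Toeplitz matrices. The proofs are in Section~6.

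\subsection*{What is borrowed and what is new}
For $r=1$, Proposition~\ref{circulant} is the Dudley--Fernique theorem together with its extension to random signs by Marcus and Pisier~\cite{MP}, whose truncation argument we follow. The chaining in Proposition~\ref{chaining} adapts Talagrand's proof~\cite{Talagrand} of Fernique's theorem on vector-valued stationary Gaussian processes, see also~\cite[Chapter~13]{LT}. Splitting a Carleson measure along dyadic boxes, as in Lemma~\ref{boxes}, is a technique of Luecking~\cite{Luecking}. The new points are the comparison of $H$ with circulant matrices built from convex combinations of blocks, and a form of Fernique's theorem which controls the $r$ largest values over all scales at once.

\subsection*{Notations}
The letters $c,C$ denote positive constants which depend at most on $\kappa$ and may change from line to line. We write $x\asymp y$ when $cy\leq x\leq Cy$. The letters $N,N'$ always denote powers of two, including $1$, and $\G_n$ is the group of the $n$ angles $2\pi k/n$ modulo $2\pi$.

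We write $\|\cdot\|$ for the Euclidean norm and for the operator norm. For a bounded operator $A$, we set $s_r(A)=\inf\{\|A-B\|:\mathrm{rank}(B)<r\}$. The Ky-Fan norms of an unbounded matrix are $+\infty$. For a family $x$ of complex numbers, $\kf{x}{r}$ is the Euclidean norm of its $r$ largest entries in modulus.

Finally, $(\eta_n)$ are independent random signs, $(g_n)$ are independent real standard Gaussian variables, and $(\gamma_n)$ are independent complex standard Gaussian variables, so that $\p(|\gamma_n|>t)=e^{-t^2}$. We set $\langle b,\gamma\rangle=\sum_n b_n\gamma_n$ and $R_\theta b=(b_ne^{\ii n\theta})_n$.

\section{A few facts on $J_L(v)$ and on random series}
\subsection{The entropy sum $J_L(v)$}
For $v\in\mathbb R_+^N$ and $\theta\in\G_N$, set
$$|v|=\sum_{m=0}^{N-1}v_m\quad\text{and}\quad d_v(\theta)^2=\sum_{m=0}^{N-1}v_m|1-e^{\ii m\theta}|^2.$$
Then $d_v(\theta-\theta')$ is a pseudo-distance on $\G_N$. For an integer $\ell\geq0$, let $\varepsilon_\ell(v)$ be the smallest $\varepsilon\geq0$ such that more than $N2^{-2^\ell}$ points of $\G_N$ satisfy $d_v(\theta)\leq\varepsilon$. For $L\geq1$, we define
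$$J_L(v)=|v|^{1/2}+\sum_{\ell\geq0\,:\,2^{2^\ell}\leq L}2^{\ell/2}\,\varepsilon_\ell(v).$$
Computing $J_L(v)$ takes one discrete Fourier transform and one sort. From the definition, $J_L(v)$ is non-decreasing in $L$ and in each $v_m$, we have $\varepsilon_{\ell+1}(v)\leq\varepsilon_\ell(v)\leq2|v|^{1/2}$, and at most $N2^{-2^\ell}$ points satisfy $d_v(\theta)<\varepsilon_\ell(v)$.

\begin{lemma}\label{elementary}
(i) The group $\G_N$ is covered by at most $2^{2^\ell}$ closed $d_v$-balls of radius $2\varepsilon_\ell(v)$.

(ii) For $\Lambda,L\geq1$, we have $J_{\Lambda L}(v)\leq C\sqrt{\log(2\Lambda)}\,J_L(v)$. In particular, $J_\Lambda(v)\leq C\sqrt{|v|\log(2\Lambda)}$.
\end{lemma}

\subsection{Classical tools}
The first fact collects the comparison and contraction principles of~\cite[Section~4.2]{LT}.
\begin{fact}\label{comparison}
For any finite family $(x_n)$ in a complex normed space,
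$$c\,\E\Big\|\sum\eta_nx_n\Big\|\leq\E\Big\|\sum\xi_nx_n\Big\|\quad\text{and}\quad
\E\Big\|\sum\xi_nx_n\Big\|^q\leq C\,\E\Big\|\sum\gamma_nx_n\Big\|^q,\quad q=1,2.$$
The expected norms of $\sum g_nx_n$ and $\sum\gamma_nx_n$ agree up to a factor $\sqrt2$. None of these expectations increases when the $x_n$ are multiplied by real scalars of modulus at most one. Complex scalars are allowed for $(\gamma_n)$.
\end{fact}

The second fact is Talagrand's majorizing measure theorem~\cite{Talagrand}.
\begin{fact}\label{MMT}
Any non-empty bounded set $S\subset\mathbb C^M$ has subsets $S_\ell$ of cardinality at most $2^{2^\ell}$ such that
$$\sup_{b\in S}\sum_{\ell\geq0}2^{\ell/2}\,\dist(b,S_\ell)\leq C\,\E\sup_{b\in S}|\langle b,\gamma\rangle|.$$
\end{fact}

The third fact is the Gaussian concentration inequality.
\begin{fact}\label{concentration}
Let $Q=\sup_{b\in S}|\langle b,\gamma\rangle|$, where $\|b\|\leq\delta$ for all $b\in S$. Then $\p(Q>\E[Q]+t)\leq e^{-t^2/\delta^2}$ for all $t>0$.
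\end{fact}

\section{The case of circulant matrices}
Let $b=(b_n)_{n\geq0}$ be a finitely supported complex sequence. Its \emph{folding} modulo $N$ is the vector $v\in\mathbb R_+^N$ with entries
$$v_m=\sum_{n\equiv m\ \mathrm{mod}\ N}|b_n|^2.$$
It satisfies $|v|=\|b\|^2$ and $\|R_\theta b-R_{\theta'}b\|=d_v(\theta-\theta')$ on $\G_N$. The numbers
$$Z(\theta)=\sum_nb_n\xi_ne^{\ii n\theta},\qquad\theta\in\G_N,$$
are the eigenvalues of an $N\times N$ circulant matrix whose diagonals are independent with variances $v_m$. The Ky-Fan norm of this matrix is $\kf{Z}{r}$.

\begin{proposition}\label{circulant}
For $1\leq r\leq N$, we have
$$c\sqrt r\,J_{N/r}(v)\leq\E\kf{Z}{r}\leq\big(\E\kf{Z}{r}^2\big)^{1/2}\leq C\sqrt r\,J_{N/r}(v).$$
The same bounds hold with $(\gamma_n)$ in place of $(\xi_n)$.
\end{proposition}
Thus averaging over the $r$ largest values amounts to stopping Dudley's entropy sum when the nets reach $N/r$ points.

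\section{The case of Hankel matrices}
We now turn to the matrix~(\ref{model}), starting with its Ky-Fan norms.

\begin{theorem}\label{kyfan}
For any sequence $(a_n)$ and any $r\geq1$,
\begin{equation}\label{main}
\E\kf{H}{r}\asymp\big(\E\kf{H}{r}^2\big)^{1/2}\asymp\Big(\sum_{n<r}(n+1)a_n^2\Big)^{1/2}+\sqrt r\,\Phi(r).
\end{equation}
\end{theorem}
The right-hand side has two parts. The sums of squares combine into $\big(\sum_n\min(n+1,r)a_n^2\big)^{1/2}$, which is the size of the first $r$ columns of $H$. By Proposition~\ref{circulant}, the remaining term is the largest expected Ky-Fan norm of a circulant matrix whose variances are a convex combination of blocks of $(a_n^2)$. Theorem~\ref{kyfan} says that nothing else can make $\kf{H}{r}$ large.

Ky-Fan norms do not control $s_r(H)$ from below when the singular values decrease quickly. The next theorem does.

\begin{theorem}\label{singular}
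Assume that $\Phi(1)<\infty$. There is an integer $C_0$, depending on $\kappa$ only, such that for all $r\geq1$
$$\E[s_r(H)]\geq c\,\Phi(C_0r)\quad\text{and}\quad\E[s_{2r}(H)]\leq C\,\Phi(r).$$
\end{theorem}

Here are two examples. First, let $a_n=1$ for $n<M$ and $a_n=0$ otherwise. A constant block of length $N$ has $d_v(\theta)^2=2N$ for all $\theta\neq0$. Taking $M/4<N\leq M/2$ for the lower bound and Lemma~\ref{elementary} for the upper bound, we get $\Phi(r)\asymp\sqrt{M\log(M/r)}$ for $r\leq M/4$.

Second, let $a_n=(n+1)^{-\alpha}$ with $\alpha>1/2$. Then $|v|\leq N^{1-2\alpha}$ on $\C_N$, so $\Phi(r)$ and $\E[s_r(H)]$ are of order $r^{1/2-\alpha}$, with constants depending also on $\alpha$. No logarithm appears in this case.

\section{Comments and extensions}
\subsection{Link with random Taylor series}
The matrix $H$ is bounded exactly when $F(z)=\sum_na_n\xi_nz^n$ is in BMOA. It is compact exactly when $F$ is in VMOA, the subspace of functions of vanishing mean oscillation~\cite{Peller}.

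\begin{corollary}\label{bmo}
The series $F$ is almost surely in BMOA if $\Phi(1)<\infty$, and almost surely outside BMOA otherwise. It is almost surely in VMOA if $\Phi(r)\to0$ as $r\to\infty$, and almost surely outside VMOA otherwise.
\end{corollary}
The conditions are therefore the same for Gaussian coefficients and for random signs. A block of length $2^k$ other than the first lies in some interval $[2^l,2^{l+1})$ with $l\geq k$. Lemma~\ref{elementary} then gives
$$\Phi(1)^2\leq C\Big(\sum_k\sigma_k^2+\sup_k\,(k+1)\sigma_k^2\Big),$$
which is finite under the conditions of~\cite{Sledd} and~\cite{NP}.

By the Adamyan--Arov--Krein theorem~\cite{Peller}, the singular values of $H$ are comparable to the errors of best rational approximation of $F$ in BMOA. Theorem~\ref{singular} gives the order of these errors for all degrees.

\subsection{Toeplitz matrices}
\begin{corollary}\label{toeplitz}
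Let $T=(a_{|i-j|}\xi_{|i-j|})_{0\leq i,j<n}$. For $1\leq r\leq n$, the expectation $\E\kf{T}{r}$ is comparable to the right-hand side of~(\ref{main}) computed for the reversed sequence $(a_{n-1},\ldots,a_1,a_0,0,0,\ldots)$.
\end{corollary}

\subsection{The convex hull is needed}
One cannot replace $\C_N$ in~(\ref{Phi}) by the set of blocks. Split $\{3^k:0\leq k<m^2\}$ into sets $\Lambda_1,\ldots,\Lambda_m$ of size $m$, and take $N\geq10\cdot3^{m^2}$. Let $a_n=1/m$ on the sets $2^jN+\Lambda_j$ and $a_n=0$ elsewhere, so that $\sum_na_n^2=1$.

At any scale, a block other than the first meets at most one of these sets. Its coefficients $a_n$ sum to at most one, so its entropy sum is at most $C$ by Proposition~\ref{circulant} for random signs. Now let $v$ be the average of the $m$ non-zero blocks of length $N$. It corresponds to $m^2$ lacunary frequencies with coefficients $m^{-3/2}$. Sidon's and Bernstein's inequalities and Proposition~\ref{circulant} give $J_N(v)\geq c\sqrt m$.

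\subsection{Other distributions}
For arbitrary independent symmetric anti-diagonals $X_n$, we can condition on their moduli and apply Theorem~\ref{kyfan} to their signs. Then $\E\kf{H}{r}$ is comparable to the expectation of the right-hand side of~(\ref{main}) with $a_n=|X_n|$. We do not know whether the deterministic formula~(\ref{main}) holds for all i.i.d.\ symmetric $\xi_n$ with finite variance. Our method also does not give sharp constants such as the one in~\cite{SV}.

\section{Proofs of the main results}
\subsection{Proof of Lemma~\ref{elementary}}
The ball $\{d_v\leq\varepsilon_\ell(v)\}$ has more than $N2^{-2^\ell}$ points. A maximal family of disjoint translates of this ball has fewer than $2^{2^\ell}$ members, and the balls with the same centers and twice the radius cover $\G_N$. This proves (i).

In $J_{\Lambda L}(v)$, the indices with $\ell=0$ or $2^\ell\leq2\log_2\Lambda$ contribute at most $C\sqrt{|v|\log(2\Lambda)}$. Any other index satisfies
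$$2^{\ell-1}=2^\ell-2^{\ell-1}\leq\log_2(\Lambda L)-\log_2\Lambda=\log_2L.$$
Its term is thus at most $\sqrt2$ times the term of index $\ell-1$, which appears in $J_L(v)$. This proves (ii).

\subsection{A chaining bound over all scales}
\begin{proposition}\label{chaining}
For finitely many $N\geq r$, let $\A_N$ be a non-empty bounded subset of $\mathbb C^M$, and let $\A$ be the union of these sets. Assume that
$$\E\sup_{b\in\A}|\langle b,\gamma\rangle|\leq\Psi,$$
and that $J_{N/r}(v)\leq\Psi$ whenever $v$ is the folding modulo $N$ of an element of $\A_N$. Then the family
$$Y(N,\theta)=\sup_{b\in\A_N}|\langle R_\theta b,\gamma\rangle|,$$
indexed by the pairs $(N,\theta)$ with $\theta\in\G_N$, satisfies $\E\kf{Y}{r}^2\leq Cr\Psi^2$.
\end{proposition}

\noindent{\bf Proof.} We first build nets which do not depend on $N$. Set $\sigma=\sup_{b\in\A}\|b\|$, which is at most $C\Psi$. Let $S_\ell\subset\A$ be given by Fact~\ref{MMT}, and set $\delta_\ell(b)=\dist(b,S_\ell)$.

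Fix $y\in S_\ell$ and an integer $0\leq k\leq2^\ell$. Call $N$ \emph{admissible} for $(y,k)$ if the orbit $\{R_\theta y:\theta\in\G_N\}$ can be covered by $2^{2^\ell}$ closed balls of $\mathbb C^M$ of radius $2^{-k}\sigma$. Every $N$ is admissible when $k=0$. If some $N$ is admissible, fix a cover for the largest one. Since the groups $\G_N$ are nested, this cover works for every admissible $N$. Let $U_\ell$ be the set of all the centers chosen in this way. Its cardinality is at most
$$2^{2^\ell}(2^\ell+1)2^{2^\ell}\leq2^{3\cdot2^\ell}.$$

Take $b\in\A_N$ with folding $v$, and let $y\in S_\ell$ be closest to $b$. By Lemma~\ref{elementary}, the orbit of $y$ under $\G_N$ is covered by $2^{2^\ell}$ balls of radius $2\varepsilon_\ell(v)+\delta_\ell(b)$. The largest $k\leq 2^\ell$ for which $N$ is admissible therefore satisfies
$$2^{-k}\sigma\leq4\varepsilon_\ell(v)+2\delta_\ell(b)+2^{-2^\ell}\sigma.$$
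It follows that for all $\theta\in\G_N$,
$$\dist(R_\theta b,U_\ell)\leq4\varepsilon_\ell(v)+3\delta_\ell(b)+2^{-2^\ell}\sigma.$$
Let $\ell_N$ be the largest $\ell$ with $2^{2^\ell}\leq N/r$, or $\ell_N=0$ if there is none. Since $\varepsilon_0(v)\leq2\sigma$, in both cases
\begin{equation}\label{chain}
\sum_{\ell=0}^{\ell_N}2^{\ell/2}\,\dist(R_\theta b,U_\ell)\leq C\Psi.
\end{equation}

We chain up to the level $\ell_N$ only. Set $U_{-1}=\{0\}$ and
$$W=\sup_{\ell\geq0}\ \max_{u\in U_\ell,\ u'\in U_{\ell-1}}\frac{|\langle u-u',\gamma\rangle|}{2^{\ell/2}\|u-u'\|},$$
with the convention $0/0=0$. A union bound gives $\p(W>t)\leq\sum_\ell2^{6\cdot2^\ell}e^{-2^\ell t^2}$, so $\E[W^2]\leq C$. Let $u_\ell(b,\theta)\in U_\ell$ be closest to $R_\theta b$. Writing $u_{\ell_N}$ as the sum of the increments $u_\ell-u_{\ell-1}$ and using~(\ref{chain}), we obtain $|\langle u_{\ell_N}(b,\theta),\gamma\rangle|\leq C\Psi W$. Hence
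\begin{equation}\label{head}
|Y(N,\theta)-Q(N,\theta)|\leq C\Psi W,
\end{equation}
where
$$Q(N,\theta)=\sup_{b\in\A_N}|\langle R_\theta b-u_{\ell_N}(b,\theta),\gamma\rangle|.$$

The remainder $Q$ is handled by concentration. Since $R_\theta\gamma$ has the law of $\gamma$, we have $\E[Y(N,\theta)]\leq\Psi$, and~(\ref{head}) gives $\E[Q(N,\theta)]\leq C\Psi$. By~(\ref{chain}), the vectors in the definition of $Q(N,\theta)$ have norm at most $C\Psi2^{-\ell_N/2}$. Moreover $2^{\ell_N}\geq\frac13\log_2(2N/r)$. For a large enough constant $C_1$, Fact~\ref{concentration} then yields
$$\p\big(Q(N,\theta)>(C_1+t)\Psi\big)\leq(r/N)^2e^{-ct^2}\quad\text{for all }t\geq0.$$
We integrate in $t$ and sum over the $N$ values of $\theta$ and over the powers of two $N\geq r$:
$$\sum_{N,\theta}\E\big[(Q(N,\theta)-C_1\Psi)_+^2\big]\leq C\Psi^2\sum_{N\geq r}\frac{r^2}{N}\leq Cr\Psi^2.$$
The proposition follows, because~(\ref{head}) implies
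$$\kf{Y}{r}\leq\sqrt r\,\Psi\,(CW+C_1)+\Big(\sum_{N,\theta}(Q(N,\theta)-C_1\Psi)_+^2\Big)^{1/2}.$$

\subsection{Proof of Proposition~\ref{circulant}}
The upper bound for $(\gamma_n)$ is Proposition~\ref{chaining} with a single $N$ and $\A_N=\{b\}$. Fact~\ref{comparison} extends it to $(\xi_n)$. By Fact~\ref{comparison} again, it is enough to prove the lower bound for $(\gamma_n)$ and for $(\eta_n)$. We write $Z^\gamma$, $Z^\eta$, and so on, for the corresponding series.

\smallskip
\noindent{\it Gaussian lower bound.} Let $L=\lfloor N/r\rfloor$, and let $\theta_1,\ldots,\theta_L$ be uniform on $\G_N$, independent of each other and of $\gamma$. Let $z$ be a function on $\G_N$ and let $z^*$ be its $r$-th largest modulus. Then
\begin{equation}\label{sample}
\E\max_{i\leq L}|z(\theta_i)|\leq z^*+\frac LN\sum_{\theta}(|z(\theta)|-z^*)_+\leq\frac{\kf{z}{r}}{\sqrt r}.
\end{equation}
Indeed $L/N\leq1/r$, so the middle term is at most the mean of the $r$ largest moduli.

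Condition on the $\theta_i$ and apply Fact~\ref{MMT} to the points $y_i=R_{\theta_i}b$. Averaging over $i$ and using~(\ref{sample}), we get
\begin{equation}\label{lowerchain}
\sum_{\ell\geq0}2^{\ell/2}\,\E\Big[\frac1L\sum_{i=1}^L\dist(y_i,S_\ell)\Big]\leq\frac{C\,\E\kf{Z^\gamma}{r}}{\sqrt r}.
\end{equation}
Fix $\ell$ with $2^{2^{\ell+2}}\leq N/r$. Set $p=2^{-2^{\ell+2}}$, so that $Lp\geq1$, and $\varepsilon=\varepsilon_{\ell+2}(v)$. Let $\beta$ be the proportion of indices $i$ with $\dist(y_i,S_\ell)<\varepsilon/2$. Group these indices according to the nearest point of $S_\ell$. By the Cauchy--Schwarz inequality,
$$(\beta L)^2\,2^{-2^\ell}\leq\#\{(i,i'):d_v(\theta_i-\theta_{i'})<\varepsilon\}.$$
The right-hand side has expectation at most $L+L^2p\leq2L^2p$. Hence $\E[\beta^2]\leq2^{1-3\cdot2^\ell}\leq1/4$ and $\E[\beta]\leq1/2$. The term of index $\ell$ in~(\ref{lowerchain}) is thus at least $2^{\ell/2}\varepsilon_{\ell+2}(v)/4$.

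This controls all the terms of $J_{N/r}(v)$ of index at least two. The other terms sum to at most $C|v|^{1/2}\leq C\,\E|Z^\gamma(\theta_1)|$, which is controlled by~(\ref{sample}).

\smallskip
\noindent{\it Random signs.} For $\lambda>0$, set $\zeta_n=g_n\mathbf 1_{|g_n|>\lambda}$ and $s^2=\E[\zeta_n^2]$. Let $v'$ be the folding of $(b_n\zeta_n)$. We claim that
\begin{equation}\label{concave}
\E[J_{N/r}(v')]\leq Cs\,J_{N/r}(v).
\end{equation}
Let $B=\{d_v\leq\varepsilon_\ell(v)\}$ and let $D^2$ be the mean of $d_{v'}^2$ over $B$. Then $\E[D^2]\leq s^2\varepsilon_\ell(v)^2$. At least half of the points of $B$, hence more than $N2^{-2^{\ell+1}}$ points, satisfy $d_{v'}\leq\sqrt2D$. Therefore $\E[\varepsilon_{\ell+1}(v')]\leq\sqrt2\,s\,\varepsilon_\ell(v)$. Together with $\varepsilon_0(v')\leq2|v'|^{1/2}$ and $\E|v'|=s^2|v|$, this proves~(\ref{concave}).

Now split $g_n=g_n\mathbf 1_{|g_n|\leq\lambda}+\zeta_n$ and condition on the moduli $|g_n|$. We use the contraction principle for the first part. For the second part, we use the upper bound already proved and~(\ref{concave}). This gives
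$$c\sqrt r\,J_{N/r}(v)\leq\E\kf{Z^g}{r}\leq\lambda\,\E\kf{Z^\eta}{r}+Cs\sqrt r\,J_{N/r}(v).$$
It remains to fix $\lambda$ so large that $Cs\leq c/2$.

\subsection{A deterministic lemma}
Let $\nu$ be the measure with density $(1-|z|^2)/\pi$ on the unit disc, so that $\int|z|^{2m}d\nu=1/((m+1)(m+2))$. For $\theta\in\G_N$, consider the box
$$B(N,\theta)=\{\rho\,e^{\ii(t-\theta)}:\ 1-1/N\leq\rho<1,\ 0\leq t<2\pi/N\}.$$
Two such boxes are nested or disjoint. The \emph{top} of $B(N,\theta)$ is its part where $\rho<1-1/(2N)$, and the tops form a partition of the disc. For a finitely supported complex sequence $f$, set
$$G(z)=\sum_n(n+3)f_n\bar z^{\,n+1}\quad\text{and}\quad\Gamma(N,\theta)^2=N\int_{B(N,\theta)}|G|^2\,d\nu.$$

\begin{lemma}\label{boxes}
The matrix $H_f=(f_{i+j})_{i,j\geq0}$ satisfies $\kf{H_f}{r}\leq C\kf{\Gamma}{r}$ for all $r\geq1$.
\end{lemma}

\noindent{\bf Proof.} For $x\in\ell^2$, set $P_x(z)=\sum_ix_iz^{i+1}$. Define two operators from $\ell^2$ to $L^2(\nu)$ by $Dx=P_x'$ and $Ax=GP_x$. Orthogonality of the monomials gives $\|D\|\leq1$ and
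$$\sum_{i,j}f_{i+j}x_iy_j=\int(P_xP_y)'\,G\,d\nu=\int\big(Dx\cdot Ay+Ax\cdot Dy\big)\,d\nu.$$
Thus $H_f=D^TA+(D^TA)^T$, and $\kf{H_f}{r}\leq2\kf{A}{r}$.

Since $G$ is bounded and $\nu(B(N,\theta))\leq4N^{-3}$, the values $\Gamma(N,\theta)$ tend to zero as $N\to\infty$. Select $r$ boxes with the largest values of $\Gamma$. Let $\lambda$ be the smallest selected value and let $\Omega$ be the union of the tops of the selected boxes. On the top of $B(N,\theta)$, we have $\sum_i|z|^{2i+2}\leq2N$. The squared Hilbert--Schmidt norm of $\mathbf 1_\Omega A$ is therefore at most $2\kf{\Gamma}{r}^2$.

Consider next the measure $d\mu=\mathbf 1_{\Omega^c}|G|^2d\nu$. For any box $B(N,\theta)$, the set $B(N,\theta)\setminus\Omega$ is covered by the maximal unselected boxes $B(N',\theta')$ contained in $B(N,\theta)$. These boxes are disjoint, so
$$\mu(B(N,\theta))\leq\lambda^2\sum1/N'\leq\lambda^2/N.$$
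By Carleson's embedding theorem~\cite[Chapter~II]{Garnett}, this implies $\int|P_x|^2d\mu\leq C\lambda^2\|x\|^2$, that is $\|\mathbf 1_{\Omega^c}A\|\leq C\lambda$. We conclude that
$$\kf{A}{r}\leq\sqrt2\,\kf{\Gamma}{r}+C\sqrt r\,\lambda\leq C\kf{\Gamma}{r}.$$

\subsection{Proof of Theorem~\ref{kyfan}}
We begin with two reductions. Suppose that $H_1$ is obtained from $H$ by setting some anti-diagonals to zero. Changing the signs of these anti-diagonals instead gives a matrix $H'$ such that
\begin{equation}\label{flip}
H_1=(H+H')/2,\quad\text{and $H'$ has the law of $H$.}
\end{equation}
In particular $\E\kf{H_1}{r}\leq\E\kf{H}{r}$.

If we keep only the $a_n$ with $n<M$, the value of $\Phi(r)$ increases to its original value as $M\to\infty$. Also, $\kf{H}{r}$ is the supremum of the Ky-Fan norms of the finite corners of $H$. By~(\ref{flip}) for the lower bound and Fatou's lemma for the upper bound, we may assume that $(a_n)$ is finitely supported.

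The anti-diagonals $n<r$ form a matrix of rank at most $r$, whose Ky-Fan norm is $\big(\sum_{n<r}(n+1)a_n^2\xi_n^2\big)^{1/2}$. By Fact~\ref{comparison}, they account for the first term of~(\ref{main}). They do not enter $\Phi(r)$. By~(\ref{flip}) and the triangle inequality, we may therefore also assume that $a_n=0$ for $n<r$. We then have $\|a\|\leq\Phi(r)$.

\smallskip
\noindent{\it Lower bound.} By Fact~\ref{comparison}, we may take $\xi_n=\eta_n$. The first $r$ columns of $H$ give $\kf{H}{r}\geq\sqrt r\,\|a\|$.

Fix $N\geq r$ and $v\in\C_N$. Let $(t_j)_{j\geq1}$ be the weights of the blocks in $v$, and set $t_0=0$. The vectors $e_\theta=N^{-1/2}(e^{\ii k\theta}\mathbf 1_{k<N})_{k\geq0}$, with $\theta\in\G_N$, are orthonormal. By Ky Fan's maximum principle, $\kf{H}{r}$ is at least the $(2,r)$-norm of the family $(\|He_\theta\|)_{\theta\in\G_N}$. Define a unit vector $u$ by
$$u_i=\Big(\frac{t_j+t_{j+1}}{2N}\Big)^{1/2}\quad\text{for }jN\leq i<(j+1)N,\ j\geq0.$$
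Pairing $He_\theta$ with $R_\theta u$ gives
$$\|He_\theta\|\geq\Big|\sum_n\psi_na_n\eta_ne^{\ii n\theta}\Big|,\quad\text{where}\quad\psi_n=\frac1{\sqrt N}\sum_{k=0}^{\min(n,N-1)}u_{n-k}.$$
If $jN\leq n<(j+1)N$ with $j\geq1$, each of the $N$ terms $u_{n-k}$ is at least $(t_j/2N)^{1/2}$, so $\psi_n\geq(t_j/2)^{1/2}$. The sequence $(t_{\lfloor n/N\rfloor}^{1/2}\,a_n)_n$ has folding $v$. The contraction principle and Proposition~\ref{circulant} then give $\E\kf{H}{r}\geq c\sqrt r\,J_{N/r}(v)$.

\smallskip
\noindent{\it Upper bound.} By Fact~\ref{comparison} and Lemma~\ref{boxes}, it is enough to prove that $\E\kf{\Gamma}{r}^2\leq Cr\Phi(r)^2$ when $f_n=a_n\gamma_n$. Since $\E\int|G|^2d\nu\leq2\|a\|^2$, the boxes with $N<r$ contribute at most
$$\sum_{N<r}\ \sum_{\theta\in\G_N}\E[\Gamma(N,\theta)^2]\leq\sum_{N<r}2N\|a\|^2\leq4r\|a\|^2.$$
For $N\geq r$, duality in $L^2$ gives $\Gamma(N,\theta)=\sup_{b\in\A_N}|\langle R_\theta b,\gamma\rangle|$. Here $\A_N$ is the set of sequences $b_n=a_n\varphi_n$ with
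$$\varphi_n=\sqrt N\,(n+3)\int_{B(N,0)}\bar z^{\,n+1}h(z)\,d\nu(z),\qquad\|h\|_{L^2(\nu)}\leq1.$$
We check in three steps that the hypotheses of Proposition~\ref{chaining} hold with $\Psi=C\Phi(r)$. The upper bound then follows, by monotone convergence in the number of scales.

\smallskip
\noindent{\it Step 1: the supremum at $\theta=0$.} Set $X(t)=\int_0^1|G(\rho e^{\ii t})|^2(1-\rho^2)\rho\,d\rho$. This process is stationary on the circle. The variable $X(0)$ is the squared norm of a Gaussian vector in a Hilbert space, and $\E[X(0)]\leq\|a\|^2$, so $\E[X(0)^2]\leq3\|a\|^4$.

Let $X^*$ be the uncentered Hardy--Littlewood maximal function of $X$. We have $\Gamma(N,0)^2\leq2X^*(0)$ for all $N$. Stationarity and the maximal inequality in $L^2$ give
$$\E[X^*(0)^2]=\E\int_0^{2\pi}X^*(t)^2\frac{dt}{2\pi}\leq C\,\E\int_0^{2\pi}X(t)^2\frac{dt}{2\pi}\leq C\|a\|^4.$$
Hence $\E\sup_N\Gamma(N,0)\leq C\|a\|$, which is the first hypothesis.

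\smallskip
\noindent{\it Step 2: bounds on $\varphi$.} We claim that
\begin{equation}\label{phibounds}
|\varphi_n|\leq\frac{2(n+3)}N\quad\text{and}\quad\sum_{j\geq1}\ \max_{jN\leq n<(j+1)N}|\varphi_n|^2\leq C.
\end{equation}
The first bound follows from the Cauchy--Schwarz inequality and $\nu(B(N,0))\leq4N^{-3}$.

For the second one, pick an integer $n_j$ in each block. Indices $j$ of the same parity give frequencies more than $N$ apart. The Fej\'er kernel of order $N$ is non-negative, has spectrum in $(-N,N)$, and is at least $4N/\pi^2$ on $[-\pi/N,\pi/N]$. Integrating against a translate of this kernel, separately for each parity, we get
$$N\int_0^{2\pi/N}\Big|\sum_jx_je^{-\ii n_jt}\Big|^2dt\leq C\sum_j|x_j|^2$$
for any finitely supported $(x_j)$. We use this on each circle of radius $\rho$. Since $\int_0^1(n+3)^2\rho^{2n+3}(1-\rho^2)\,d\rho\leq1$, we obtain
$$N\int_{B(N,0)}\Big|\sum_jx_j(n_j+3)\bar z^{\,n_j+1}\Big|^2d\nu\leq C\sum_j|x_j|^2.$$
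By duality $\sum_j|\varphi_{n_j}|^2\leq C$, which proves~(\ref{phibounds}).

\smallskip
\noindent{\it Step 3: the entropy sums.} For a sequence $b$, write $Z_b=(\langle R_\theta b,\gamma\rangle)_{\theta\in\G_N}$. By the lower bound in Proposition~\ref{circulant}, the second hypothesis follows from
\begin{equation}\label{goal}
\E\kf{Z_b}{r}\leq C\sqrt r\,\Phi(r)\quad\text{for all }b\in\A_N.
\end{equation}
Since $a_0=0$, we can split $b$ into its restriction to $[N,\infty)$ and its restrictions to the intervals $[N',2N')$ with $N'<N$.

By~(\ref{phibounds}), there is a finitely supported probability vector $(t_j)_{j\geq1}$ such that $|b_n|^2\leq Ct_{\lfloor n/N\rfloor}a_n^2$ for $n\geq N$. The contraction principle and Proposition~\ref{circulant} bound the contribution of the first piece by $C\sqrt r\,\Phi(r)$.

On $[N',2N')$, we have $|b_n|\leq C(N'/N)a_n$. Let $a'$ be the restriction of $a$ to this interval and let $Z'$ be the restriction of $Z_{a'}$ to $\G_{N'}$. We have $\E\kf{Z'}{r}^2\leq Cr\Phi(r)^2$. For $N'\geq r$ this is Proposition~\ref{circulant}, because the folding of $a'$ modulo $N'$ lies in $\C_{N'}$. For $N'<r$ it follows from $\E\kf{Z'}{r}^2\leq N'\|a\|^2$. The group $\G_N$ is a union of $N/N'$ cosets of $\G_{N'}$, and on each of them $Z_{a'}$ has the law of $Z'$. Therefore
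$$\E\kf{Z_{a'}}{r}^2\leq C\,\frac N{N'}\,r\,\Phi(r)^2.$$
By the contraction principle, the piece on $[N',2N')$ contributes at most $C(N'/N)^{1/2}\sqrt r\,\Phi(r)$. Summing over the powers of two $N'<N$ proves~(\ref{goal}), and the theorem.

\subsection{Proof of Theorem~\ref{singular}}
Let $H^{(R)}$ be the matrix obtained from $H$ by setting $a_n=0$ for $n<R$, and let $\Phi^{(R)}$ be the corresponding function~(\ref{Phi}). We have $\Phi^{(R)}(R)=\Phi(R)$.

Since $H-H^{(r)}$ has rank at most $r$,
\begin{equation}\label{tail}
s_{2r}(H)\leq s_r(H^{(r)})\leq\kf{H^{(r)}}{r}/\sqrt r.
\end{equation}
Theorem~\ref{kyfan} then gives the upper bound.

For the lower bound, set $q=2r$ and $R=\Lambda q$, where $\Lambda\geq1$ is an integer. Lemma~\ref{elementary}(ii) gives
$$\Phi^{(R)}(q)\leq C\sqrt{\log(2\Lambda)}\,\Phi(R).$$
Indeed, for $q\leq N<R$ the blocks of the truncated sequence satisfy $|v|\leq\Phi(R)^2$, and $N/q\leq\Lambda$. For $N\geq R$ they are blocks of the original sequence, and $N/q=\Lambda N/R$. We now apply Theorem~\ref{kyfan} to both Ky-Fan norms in the inequality
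$$\kf{H^{(R)}}{R}\leq\kf{H^{(R)}}{q}+\sqrt R\;s_q(H^{(R)}).$$
This gives
$$\E[s_{2r}(H^{(R)})]\geq\Big(c-C\sqrt{\log(2\Lambda)/\Lambda}\Big)\,\Phi(R).$$
Fix $\Lambda$ so that the bracket is at least $c/2$. By~(\ref{flip}) and Weyl's inequality, $2s_{2r}(H^{(R)})\leq s_r(H)+s_r(H')$, where $H'$ has the law of $H$. The lower bound follows with $C_0=2\Lambda$.

\subsection{Proof of Corollary~\ref{bmo}}
Changing finitely many $\xi_n$ changes $H$ by a bounded matrix of finite rank. Boundedness and compactness of $H$ are thus tail events, of probability zero or one.

If $\Phi(1)<\infty$, then $\E\|H\|<\infty$ by Theorem~\ref{kyfan}. Assume that $\Phi(1)=\infty$, and let $H_M$ and $\Phi_M$ correspond to the sequence $(a_n\mathbf 1_{n<M})$. By~(\ref{main}) and the Paley--Zygmund inequality, $\p(\|H_M\|\geq c\,\Phi_M(1))\geq c$. By~(\ref{flip}), $\p(\|H\|\geq c\,\Phi_M(1))\geq c/2$. Since $\Phi_M(1)\to\infty$, the matrix $H$ is unbounded with positive probability, hence almost surely.

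If $\Phi(r)\to0$, then $H^{(r)}$ is almost surely bounded for large $r$, and so is $H$. By~(\ref{tail}), $\E[s_{2r}(H)]\to0$, so $H$ is almost surely compact. Conversely, if $H$ is almost surely compact, then $\Phi(1)<\infty$ and $\E[s_r(H)]\to0$ by dominated convergence. Since $\Phi$ is non-increasing, Theorem~\ref{singular} gives $\Phi(r)\to0$.

\subsection{Proof of Corollary~\ref{toeplitz}}
Set $f_d=a_d\xi_d$ and let $L$ be the lower triangular part of $T$, diagonal included. Reversing the order of the rows of $L$ gives the Hankel matrix of the reversed sequence. By Theorem~\ref{kyfan}, we only have to show that $\E\kf{T}{r}\asymp\E\kf{L}{r}$.

We have $T=L+L^T-f_0I$, and $f_0I$ is the diagonal of $L$, so $\kf{T}{r}\leq3\kf{L}{r}$. For the converse, the argument~(\ref{flip}) and the triangle inequality allow us to assume that $(f_d)$ is supported on one of the three sets $\{0\}$, $\{d>n/2\}$ and $\{1\leq d\leq n/2\}$. In the first case $L=T$. In the second case, the non-zero part of $L$ is a submatrix of $T$.

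In the third case, set $K(\theta)=\sum_d(1-d/n)f_d\cos(d\theta)$. For any real $\alpha$, the vectors $n^{-1/2}(e^{\ii k(\theta+\alpha)})_{k<n}$, with $\theta\in\G_n$, form an orthonormal basis. In this basis the diagonal entries of $T$ are $2K(\theta+\alpha)$. Since $\G_{2n}$ consists of two cosets of $\G_n$, the family $(K(\theta+\alpha))_{\theta\in\G_{2n}}$ has $(2,r)$-norm at most $\kf{T}{r}$. The same bound then holds for
$$\frac{K(\theta-\alpha)-K(\theta+\alpha)}2=\sum_d(1-d/n)f_d\sin(d\alpha)\sin(d\theta).$$
By symmetry, we may replace $\sin(d\alpha)$ by $|\sin(d\alpha)|$ without changing the expected norm. Jensen's inequality in $\alpha$ then allows us to replace it by its mean $2/\pi$. Finally, the contraction principle removes the factors $1-d/n\geq1/2$ from both the sine and the cosine series. We obtain
$$\E\,\Big\|\Big(\sum_df_de^{\ii d\theta}\Big)_{\theta\in\G_{2n}}\Big\|_{(2,r)}\leq(2+\pi)\,\E\kf{T}{r}.$$
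The left-hand side is the expected Ky-Fan norm of a $2n\times2n$ circulant matrix which contains $L$ as a submatrix. This completes the proof.

\end{document}
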